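# Almost all vertex-transitive graphs of fixed valency at least four are not Cayley graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge4$ and all large $n$, there are at least $\exp(n/(\log n)^{400})$ connected $d$-valent vertex-transitive graphs with at most $n$ vertices. This is optimal up to the power of $\log n$. It disproves, for every $d\geq 4$, two conjectures of Potočnik, Spiga and Verret, one of which is the fixed-valency McKay–Praeger conjecture.

## 1. Introduction

Let $VT_d(n)$ be the number of isomorphism classes of connected simple $d$-valent vertex-transitive graphs with at most $n$ vertices. Let $CAY_d(n)$ count the Cayley graphs among them.

### Previous results

McKay and Praeger [MP] conjectured that almost all vertex-transitive graphs are Cayley graphs. Su and Xia [SX] recently proved this when the valency is unrestricted.

For fixed valency, Potočnik, Spiga and Verret [PSV, Theorems 1.1 and 1.2] proved
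$$CAY_d(n)=n^{\Theta(d\log n)}\quad(d\ge3),\qquad VT_3(n)=n^{\Theta(\log n)}.\tag{1}$$
They conjectured [PSV, Conjectures 1.3 and 1.5] that, for some constant $b$ and every $d\ge 3$,
$$VT_d(n)\le n^{bd\log n}\qquad\text{and}\qquad CAY_d(n)/VT_d(n)\to1 .$$
To my knowledge, the best previous lower bound for $VT_d(n)$ is the bound $n^{\Omega(d\log n)}$ from (1).

### New results

**Theorem 1.** For every $d\ge4$ and all sufficiently large $n$,
$$VT_d(n)\ \ge\ \exp\!\big(n/(\log n)^{400}\big).$$
In particular $CAY_d(n)/VT_d(n)\to0$, and both conjectures fail for every $d\ge4$.

There are at most $n^{dn+1}$ $d$-valent graphs of order at most $n$. Theorem 1 therefore determines $\log VT_d(n)$ up to a polylogarithmic factor. I have not tried to optimise the exponent 400. By (1), the lower bound cannot extend to $d=3$. Whether $CAY_3(n)/VT_3(n)\to1$ is not decided here.

A typical graph is in fact far from having a regular group of automorphisms.

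**Corollary 2.** Fix $d\ge4$. Among the graphs counted by $VT_d(n)$, the proportion having a vertex-transitive group of automorphisms of order at most $\exp(\sqrt n/(\log n)^{201})$ tends to $0$.

### Method and credit

We take the viewpoint of normal quotients, as in the analysis of Devillers, Giudici, Li and Praeger [DGLP, §5]. Their key dichotomy is whether an orbit of a normal subgroup contains two vertices at distance two. If none does, the subgroup is semiregular and the graph covers its quotient. If one does, local 2-distance transitivity forces a degenerate or complete multipartite situation.

Our graphs fall under the second case, which vertex-transitivity alone no longer controls. We construct many 4-valent graphs over one cubic normal quotient, with fibres containing vertices at distance two. These graphs are classified by the invariant vectors in the cokernel of a linear map (§2). The rest of the paper makes this space of invariants nearly as large as the graph.

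Encoding parity equations in graphs is an idea of Cai, Fürer and Immerman [CFI], and vertex-transitive versions appear in [FKPV]. Section 5 exploits the large middle layers of a modular group algebra, as do Kovács and Newman [KN] and Xia and Zheng [XZ] for other purposes.

### Notation

Put $\mathbb F=\mathbb F_2$. Chains and cochains have coefficients in $\mathbb F$, and groups act on the left. For a finite group $G$ and $\alpha\in\mathbb FG$, define
$$\operatorname{Ann}(\alpha)=\{\zeta\in\mathbb FG:\zeta\alpha=0\},\qquad \mu(G,\alpha)=\dim\operatorname{Hom}_G(\operatorname{Ann}(\alpha),\mathbb F).$$
Thus $\mu(G,\alpha)$ is the dimension of the space of $G$-invariant linear functionals on the left ideal $\operatorname{Ann}(\alpha)$.

If $G_0\le G$ and $\alpha\in\mathbb FG_0$, then the annihilator in $\mathbb FG$ is induced from the annihilator in $\mathbb FG_0$. Hence
$$\mu(G,\alpha)=\mu(G_0,\alpha).\tag{2}$$

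Sections 2–4 construct $2^{\mu(G,\alpha)}$ graphs of order $O(|G|)$ from suitable pairs $(G,\alpha)$. Sections 5 and 6 supply pairs with $\mu(G,\alpha)\ge |G|/(\log|G|)^{O(1)}$.

## 2. Graphs over a fixed normal quotient

Call three involutions $s,a,b$ of a finite group $W$ *admissible* if every nonempty word in them of length at most four, with no two consecutive letters equal, is nontrivial in $W$. Define
$$\mathcal U=\{\xi:W\to\mathbb F\mid \xi(ws)=\xi(wa)=\xi(wbabab)=\xi(w)\text{ for all }w\},$$
$$\mathcal V=\{c:W\to\mathbb F\mid c(wa)=c(wb)=c(w)\text{ for all }w\},$$
$$(D\xi)(w)=\xi(w)+\xi(wb)+\xi(wab).$$
Using $ab\cdot babab=bab$, one checks that $D$ maps $\mathcal U$ into $\mathcal V$. The group $W$ acts on both spaces by left translation, and $D$ is equivariant.

**Proposition 3.** Suppose that $s,a,b$ are admissible and that $\xi\mapsto(\xi(1),\xi(b))$ maps $\ker D$ onto $\mathbb F^2$. Then
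$$VT_4(4|W|)\ge |(\mathcal V/D\mathcal U)^W|.$$

*Proof.* The map $D$ acts separately on each left coset of $\langle s,a,b\rangle$, and $W$ permutes these cosets transitively. Restriction to $\langle s,a,b\rangle$ is therefore injective on invariant classes. So we may assume $W=\langle s,a,b\rangle$.

For $c\in\mathcal V$, let $\Gamma_c$ have vertex set $W\times\mathbb F^2$ and the following edges:
$$\begin{aligned}
a\text{-edges:}\quad &(w,x,y)\sim(wa,\ x,\ x+y+c(w)),\\
b\text{-edges:}\quad &(w,x,y)\sim(wb,\ y,\ x),\\
s\text{-edges:}\quad &(w,x,y)\sim(ws,\ x,\ y')\quad\text{for both }y'\in\mathbb F.
\end{aligned}$$
This is a simple 4-valent graph. Within a fibre $\{w\}\times \mathbb F^2$, a walk labelled $ss$ can change $y$, and a walk labelled $bssb$ can change $x$. Hence $\Gamma_c$ is connected.

*Transitivity.* Left translation by $g\in W$ is an isomorphism $\Gamma_c\to\Gamma_{gc}$. For $\xi\in\mathcal U$, the map
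$$(w,x,y)\mapsto(w,\ x+\xi(w),\ y+\xi(wb))\tag{3}$$
is an isomorphism $\Gamma_c\to\Gamma_{c+D\xi}$. If the class of $c$ is $W$-invariant, it follows that $\operatorname{Aut}\Gamma_c$ is transitive on the fibres. By hypothesis, $\ker D$ acts transitively on the fibre over $1$. Thus $\Gamma_c$ is vertex-transitive.

*Isomorphisms preserve edge labels.* By admissibility, the labels around a 4-cycle consist, cyclically, of two pairs of equal consecutive letters. Each vertex lies on only one $a$-edge and one $b$-edge, so all four labels are $s$. Conversely, the $s$-edges form disjoint 4-cycles. So the $s$-edges are exactly the edges in 4-cycles.

Consequently the map $\theta(w,x,y)=(w,x,y+1)$, which sends a vertex to the opposite vertex of its 4-cycle, is determined by the abstract graph. It sends $a$-edges to edges and $b$-edges to non-edges. This distinguishes the other two labels.

*Different invariant classes give different graphs.* Let $f:\Gamma_c\to\Gamma_{c'}$ be an isomorphism, where both classes are invariant. Since $f$ preserves labels and the graphs are connected, $f$ permutes the fibres by a left translation. Replacing $c$ by a translate, which lies in the same class, we may assume that $f$ fixes every fibre.

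As $f$ commutes with $\theta$, it changes $x$ to $x+\xi(w)$ for some function $\xi$. The $b$-edges show that $f$ has the form (3). The $s$-edges and $a$-edges give $\xi(ws)=\xi(wa)=\xi(w)$ and
$$c(w)+c'(w)=\xi(w)+\xi(wb)+\xi(wab).$$
The left side is unchanged on replacing $w$ by $wb$, so $\xi(wab)=\xi(wbab)$ for all $w$. Hence $\xi\in\mathcal U$ and $c+c'\in D\mathcal U$. ∎

In this proof $\ker D$ is a normal subgroup of $\operatorname{Aut}\Gamma_c$. The corresponding normal quotient is $\operatorname{Cay}(W,\{s,a,b\})$, independently of $c$.

## 3. Invariant classes from homology

A *complex* will mean a finite two-dimensional cell complex that is a union of triangles, each with three distinct vertices. Parallel edges are allowed. A *flag* is an incident triple consisting of a vertex, an edge and a triangle.

A *necklace* is a subcomplex formed by a cyclic sequence of at least four triangles, in which consecutive triangles meet in exactly one vertex and other pairs are disjoint. Its *core* is the cycle formed by taking, in each triangle, the edge joining its two shared vertices. A necklace deformation retracts onto its core.

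**Proposition 4.** Let a group $K$ act on a complex $X$, regularly on flags, and fix a flag $(v_0,e_0,t_0)$. Assume the following.

1. There are admissible involutions $s,a,b\in K$ such that $\langle s,a\rangle$ is the stabiliser of $e_0$. Both $a$ and $b$ stabilise $t_0$, with $a$ exchanging the ends of $e_0$ and $b$ exchanging the two vertices other than $v_0$.
2. There are a subgroup $G\trianglelefteq K$ and a necklace $\mathcal N$, with core $\gamma$, such that the translates $g\mathcal N$ for $g\in G$ are pairwise disjoint, and the stabiliser in $K$ of their union is $G$.

Let $Z=\{\zeta\in\mathbb FG:\zeta\gamma\text{ is a boundary in }X\}$. Then
$$VT_4\big(2^{|K:G|+2}|K|\big)\ge|\operatorname{Hom}_G(Z,\mathbb F)|.$$

*Proof.* **Step 1: the group $W$.** Call the $G$-orbit of a triangle its *colour*, and let $Y$ be the set of colours. Then $K$ acts on $Y$, and $|Y|\le|K:G|$. Put $B=\mathbb F^Y$ and $W=B\rtimes K$.

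Let $\lambda\in B$ be the indicator of the colour of $t_0$. It commutes with $a$ and $b$. We apply Proposition 3 to the triple $(s,\lambda a,b)$, which is admissible because its image in $K$ is.

Flag-regularity shows that $\langle a,b\rangle\cong S_3$ is the stabiliser of $t_0$. Thus $b(\lambda a)b(\lambda a)b=a$ and $(\lambda ab)^3=\lambda$. So $\mathcal U$ and $\mathcal V$ consist of the functions that are right-invariant under $\langle s,a,\lambda\rangle$ and $\langle a,b,\lambda\rangle$, respectively.

Right multiplication of $(\omega,h)\in W$ by $\lambda$ flips the coordinate of $\omega$ at the colour of $ht_0$. Also, $\langle s,a\rangle$ is transitive on the triangles containing $e_0$. Writing $e=he_0$ and $t=ht_0$, we obtain these descriptions.

- $\mathcal U$ consists of the functions $\xi(\omega,e)$ that do not depend on $\omega(y)$ whenever $e$ lies in a triangle of colour $y$.
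- $\mathcal V$ consists of the functions $c(\omega,t)$ that do not depend on $\omega(y)$ when $t$ has colour $y$.
- $D$ is the coboundary map $\delta$, applied for each fixed $\omega$. Indeed, $e_0,be_0,abe_0$ are the three edges of $t_0$.

Take the coboundaries of the indicators of the vertices of $t_0$, independent of $\omega$. They lie in $\ker D$ and verify the surjectivity hypothesis of Proposition 3.

**Step 2: some elements of $D\mathcal U$.** For $I\subseteq Y$, put $\omega_I=\prod_{y\in I}\omega(y)$. These monomials form a basis of the functions on $B$. Let $X_I$ be the union of the closed triangles with colours in $I$.

> $(*)$ If a 1-cochain $u$ vanishes on every cycle of $X_I$ that bounds in $X$, then $\omega_I\,\delta u\in D\mathcal U$.

Indeed, by linear algebra there is a cochain $z$ that agrees with $u$ on $X_I$ and vanishes on all boundaries. Then $\omega_I(u+z)\in\mathcal U$, and its image under $D$ is $\omega_I\,\delta u$.

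**Step 3: invariant classes.** Let $J$ be the set of colours occurring in $\mathcal N$. Then $X_J$ is the disjoint union of the $g\mathcal N$, and $H_1(X_J)$ has basis $\{g\gamma:g\in G\}$.

Given $f\in\operatorname{Hom}_G(Z,\mathbb F)$, extend it linearly to $\mathbb FG\cong H_1(X_J)$. Represent the extension by a cocycle on $X_J$, and extend this by zero to a cochain $u_f$ on $X$. Then $\delta u_f$ vanishes on $X_J$, and $u_f(\zeta\gamma)=f(\zeta)$ for $\zeta\in Z$. Therefore
$$c_f=\omega_J\,\delta u_f\in\mathcal V.$$

We claim that the class of $c_f$ is fixed by $BG$.

An element $g\in G$ changes $c_f$ by $\omega_J\,\delta(gu_f+u_f)$. For $\zeta\in Z$ we have
$$(gu_f+u_f)(\zeta\gamma)=f(g^{-1}\zeta)+f(\zeta)=0.$$
Since $gu_f+u_f$ restricts to a cocycle on $X_J$, statement $(*)$ applies.

Flipping $\omega(y)$ leaves $c_f$ unchanged if $y\notin J$. If $y\in J$, it changes $c_f$ by $\omega_{J\setminus\{y\}}\,\delta u_f$. Removing the colour $y$ removes one triangle from every necklace, so all components of $X_{J\setminus\{y\}}$ are contractible. Hence $u_f$ vanishes on all cycles of this subcomplex, and $(*)$ applies again. This proves the claim.

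Let $\widehat c_f=\sum_h hc_f$, where $h$ runs over a transversal of $G$ in $K$ containing $1$. Since $BG\trianglelefteq W$, the class of $\widehat c_f$ is $W$-invariant.

**Step 4: these classes are distinct.** By assumption 2, $hJ\ne J$ for $h\notin G$. So the coefficient of $\omega_J$ in $\widehat c_f$ is $\delta u_f$.

Suppose $\widehat c_f+\widehat c_{f'}=D\xi$, and let $\xi_J$ be the coefficient of $\omega_J$ in $\xi$. The description of $\mathcal U$ shows that $\xi_J$ vanishes on every edge of $X_J$. Comparing coefficients shows that $u_f+u_{f'}+\xi_J$ is a cocycle of $X$. Evaluating it on the boundary $\zeta\gamma$ gives $f(\zeta)=f'(\zeta)$ for all $\zeta\in Z$.

Proposition 3 now gives the result. ∎

## 4. Realising an annihilator

Let
$$\Delta=\langle s,a,b\mid s^2=a^2=b^2=(sa)^2=(ab)^3=1\rangle .$$

Let $\Sigma_0$ be the double cover of the octahedron branched at its six vertices. All symmetries of the octahedron lift, giving a group $P_0$ of order 96 that is regular on the flags of $\Sigma_0$. It is a quotient of $\Delta$, where $s,a,b$ change respectively the triangle, the vertex and the edge of a base flag. In $P_0$, the element $sb$ has order 8, and $(sb)^4$ is the central deck transformation.

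The three antipodal pairs of the octahedron divide the vertices into three *types*. Each triangle has one vertex of each type. Number the types so that $s,a,b$ act on them as $1,(12),(23)$. Orientation gives a character $\operatorname{sgn}:P_0\to\{\pm1\}$ equal to $-1$ on $s,a,b$.

Given surjections $\Delta\to H\to P_0$ with $H$ finite, let $X(H)$ be the associated regular map. Its flags are the elements $h\in H$, with $h$ glued to $hs,ha,hb$. Its vertices, edges and triangles are the left cosets of $\langle s,b\rangle$, $\langle s,a\rangle$ and $\langle a,b\rangle$. It is a closed connected surface on which $H$ acts flag-regularly. It inherits the vertex types from $\Sigma_0$, so it is a complex in the sense of §3.

**Proposition 5.** Let $H$ be as above, and suppose that $\langle sb\rangle$ contains an involution $\rho$ central in $H$. Let $G\trianglelefteq H$ lie in the kernel of $H\to P_0$ and satisfy $G\cap\langle s,b\rangle=1$. Let $\alpha\in\mathbb FG$ be a sum of at most $L$ group elements, each a word of length at most $L$ in $s,a,b$. Then
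$$VT_4(C|G|)\ge2^{\mu(G,\alpha)},$$
where $C$ depends only on $L$ and $|H:G|$.

*Proof.* Put $X=X(H)$, with base flag $(v_0,e_0,t_0)$. The group $G$ preserves types and acts freely on vertices.

**Step 1: a short cycle with the required annihilator.** The central element $\rho$ fixes every vertex and acts as a half-turn at $v_0$. Put $e_1=be_0$, and consider the closed curves
$$\gamma_0=e_0+\rho e_0,\qquad\gamma_1=e_1+\rho e_1.$$
Each has two vertices, one of which is $v_0$. Their other vertices have types 2 and 3, respectively. So $g\gamma_0$ and $\gamma_1$ are disjoint for $1\ne g\in G$.

The curves $\gamma_0$ and $\gamma_1$ meet only at $v_0$. They cross there, since their edges occur in the cyclic order $e_0,e_1,\rho e_0,\rho e_1$. It follows that the mod 2 intersection number of $\zeta\gamma_0$ with $g\gamma_1$ is the coefficient of $g$ in $\zeta$. Hence $\zeta\gamma_0$ bounds only if $\zeta=0$, and
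$$\zeta\alpha\gamma_0\text{ bounds in }X\iff\zeta\in\operatorname{Ann}(\alpha).\tag{4}$$

For each term $g$ of $\alpha$, walk from $v_0$ to $gv_0$ in at most $L$ steps, go round $g\gamma_0$, and return by the same route. Concatenation gives a closed walk whose chain is $\alpha\gamma_0$. Adding backtracks if necessary, we may assume that its length $k$ is at least 6. The length is bounded in terms of $L$.

**Step 2: thickening.** Let $m=2^{2k+1}+1$. Define a complex $\widehat X$ whose cells are the cells of $X$ together with a labelling of their vertices by elements of $\mathbb Z_m$. Faces are obtained by restricting labels.

Let $H$ act by moving cells and multiplying labels by $\operatorname{sgn}$. Let $\mathbb Z_m^3$ act by adding its $i$th coordinate to the labels of vertices of type $i$. Then $K=\mathbb Z_m^3\rtimes H$ is regular on the flags of $\widehat X$. Since $G$ centralises $\mathbb Z_m^3$, it is normal in $K$.

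Give the base flag the labels zero. Put $\eta=(0,0,1)$ and $\widehat s=\eta s$. Then $\widehat s$ is an involution and $(\widehat sa)^2=(0,0,2)$. As $m$ is odd,
$$\langle\widehat s,a\rangle=\langle\eta\rangle\rtimes\langle s,a\rangle,$$
which is the stabiliser of the base edge.

We check that $(\widehat s,a,b)$ is admissible. Words of odd length are nontrivial by $\operatorname{sgn}$. The other relevant words are conjugate to $xy$, $xyxz$ or $(xy)^2$, where $x,y,z$ are distinct letters. The action on types excludes the first two forms and $(ab)^2$. The word $(\widehat sb)^2$ is nontrivial in $P_0$, and $(\widehat sa)^2\neq1$ by the computation above. So assumption 1 of Proposition 4 holds.

**Step 3: a cycle of $\widehat X$ bounds if and only if its projection to $X$ bounds.** Projection and the zero labelling are chain maps. It therefore suffices to show that each cycle is homologous to the zero-labelled copy of its projection.

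For an edge $e=uv$, write $(e;i,j)$ for its copy with labels $i$ at $u$ and $j$ at $v$. Put
$$p(u,i)=(e;i,0)+(e;0,0).$$
Modulo boundaries, this is independent of the edge $e$ at $u$. For two edges at $u$ in a common triangle $t$, the difference is the boundary of $(t;i,0,0)+(t;0,0,0)$, and the triangles around $u$ link all edges at $u$.

For a triangle $t$ containing $e$, the boundary of
$$(t;i,j,0)+(t;i,0,0)+(t;0,j,0)+(t;0,0,0)$$
shows that $(e;i,j)\equiv(e;0,0)+p(u,i)+p(v,j)$ modulo boundaries. On summing over a cycle, the terms $p(\cdot,\cdot)$ cancel in pairs, as required.

**Step 4: the necklace.** For each step of the walk in Step 1, choose a triangle containing that edge. Assign the $2k$ distinct labels $2,4,\ldots,2^{2k}$ to the $k$ vertex occurrences of the closed walk and the $k$ occurrences of third vertices. The labelled triangles form a necklace $\mathcal N\subseteq\widehat X$ whose core $\gamma$ projects to $\alpha\gamma_0$.

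The group $G$ preserves labels and acts freely on the vertices of $X$. So the translates $g\mathcal N$ are pairwise disjoint.

Suppose $h\in K$ stabilises their union. After multiplying $h$ by an element of $G$, we may assume $h\mathcal N=\mathcal N$. For two vertices of the same type, $h$ preserves the difference of their labels up to sign. The differences $2^i-2^{i'}$, for distinct $i,i'\in\{1,\dots,2k\}$, are pairwise distinct modulo $m$. Hence $h$ stabilises every pair of vertices of $\mathcal N$ of the same type.

Each type occurs on at least $k/2\ge3$ vertices of $\mathcal N$. So $h$ fixes every vertex of $\mathcal N$, and thus fixes a flag. Therefore $h=1$, and assumption 2 of Proposition 4 holds.

By Step 3 and (4), the ideal $Z$ in Proposition 4 is $\operatorname{Ann}(\alpha)$. Finally, $|K:G|=m^3|H:G|$ is bounded in terms of $L$ and $|H:G|$. ∎

## 5. An annihilator with many invariant functionals

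Fix an even integer $j\ge2$. Let $r\ge3$, put $\ell=jr$, and let $N>\ell+j$ be a power of 2. Let $A$ be elementary abelian of order $2^\ell$, with basis $x_\nu$ for $\nu\in\mathbb Z_\ell$. Define
$$G_0=(A\rtimes\langle\sigma\rangle)\times\langle g\rangle,$$
where $\sigma$ has order $2r$, $\sigma x_\nu\sigma^{-1}=x_{\nu+j}$, and $g$ has order $N$. Put
$$\alpha=(g+x_0)(g+x_1)\cdots(g+x_{j-1})+(1+g)^j\sigma^{-1}.\tag{5}$$
This expression does not depend on $r$ or $N$.

**Proposition 6.** There is $c_j>0$, depending only on $j$, such that $\mu(G_0,\alpha)\ge c_j2^{jr}/r^{10}$.

*Proof.* In the commutative ring $R=\mathbb F[A\times\langle g\rangle]$, put $z=1+g$ and $y_\nu=g+x_\nu$. These elements generate the augmentation ideal and satisfy
$$y_\nu^2=z^2,\qquad z^N=0.$$
Write $y_S=\prod_{\nu\in S}y_\nu$. The monomials $z^ey_S$, for $0\le e<N$ and $S\subseteq\mathbb Z_\ell$, span $R$ and so form a basis by dimension. Multiplication by $z$ or by $y_\nu$ sends each basis monomial to a basis monomial or to zero. It never sends two basis monomials to the same nonzero one.

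Put $Y_i=y_{ji}y_{ji+1}\cdots y_{ji+j-1}$. An element $v=\sum_{i\in\mathbb Z_{2r}}v_i\sigma^i$, with $v_i\in R$, lies in $\operatorname{Ann}(\alpha)$ exactly when
$$Y_iv_i=z^jv_{i+1}\quad\text{for all }i.\tag{6}$$

**Step 1: solutions from lattice paths.** A *profile* is a function $h:\mathbb Z\to\mathbb Z_{\ge0}$ such that:

- $|h(\nu+1)-h(\nu)|=1$ for all $\nu$;
- $h(\nu)+h(\nu+\ell)$ is constant;
- any $\ell$ consecutive integers include a multiple of $j$ at which $h$ vanishes.

A profile has period $2\ell$, and its values are less than $\ell$. Define
$$S_\nu=\{\kappa\bmod\ell:\ \nu\le\kappa<\nu+\ell,\ h(\kappa+1)>h(\kappa)\},\qquad M_\nu=z^{h(\nu)}y_{S_\nu}.$$
The steps of $h$ at $\nu$ and $\nu+\ell$ are opposite, so $S_{\nu+1}=S_\nu\mathbin\triangle\{\nu\}$. Considering an upward and a downward step separately gives $y_\nu M_\nu=zM_{\nu+1}$. Consequently
$$Y_iM_{ji}=z^jM_{j(i+1)}\ne0,\tag{7}$$
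where nonvanishing follows from $N>\ell+j$. Thus $v^h=\sum_iM_{ji}\sigma^i$ lies in $\operatorname{Ann}(\alpha)$.

**Step 2: invariant functionals.** For $v\in\operatorname{Ann}(\alpha)$, let $f_h(v)$ be the coefficient of $M_{ji}$ in $v_i$. This is independent of $i$, as one sees by comparing coefficients of the monomial (7) in (6).

The monomial $M_0$ determines $h$. Hence $f_h(v^{h'})$ is $1$ if $h=h'$ and $0$ otherwise, so the $f_h$ are linearly independent.

Choose $i$ with $h(ji)=0$. The monomial $M_{ji}$ does not occur in any element of $zR$, so $f_h(zv)=0$.

Given a residue $\kappa$ modulo $\ell$, choose a representative at which $h$ steps downward. Choose $ji\in(\kappa-\ell,\kappa]$ with $h(ji)=0$. Then $M_{ji}$ involves neither $z$ nor $y_\kappa$, and so does not occur in any element of $y_\kappa R$. Thus $f_h(y_\kappa v)=0$.

Each $f_h$ is therefore invariant under $A\times\langle g\rangle$. Moreover, $f_h(\sigma v)=f_{h'}(v)$, where $h'(\nu)=h(\nu+j)$. The sums of the $f_h$ over the orbits of this shift are linearly independent and $G_0$-invariant. Each orbit has size at most $2r$, so
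$$\mu(G_0,\alpha)\ge\frac{\text{number of profiles}}{2r}.$$

**Step 3: counting profiles.** Put $u=j\lfloor r/3\rfloor$. Exactly $\binom u{u/2}\ge2^u/(u+1)$ sequences in $\{\pm1\}^u$ have all initial sums nonnegative. The same number have all terminal sums nonnegative.

Both properties are increasing. Harris's inequality [H] says that increasing events in a product of two-point probability spaces are nonnegatively correlated. So at least $2^u/(u+1)^2$ sequences have both properties. At least $2^u/(u+1)^3$ of these share one total sum $e\ge1$. Their initial sums all lie in $[0,e]$.

Take any three such sequences $\beta_1,\beta_2,\beta_3$. Starting at $h(0)=0$, use the steps
$$\beta_1,\quad-\beta_2,\quad\beta_3,$$
followed by $(\ell-3u)/2$ copies of $(-1,+1)$. The resulting path stays in $[0,e]$ and ends at $h(\ell)=e$. Extend it by $h(\nu+\ell)=e-h(\nu)$.

This function vanishes at $0,\ 2u,\ \ell+u,\ 2\ell$. These are multiples of $j$ with successive gaps at most $\ell$, so $h$ is a profile. There are therefore at least
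$$\frac{2^{3u}}{(u+1)^9}\ge\frac{2^{jr-2j}}{(jr+1)^9}$$
profiles. ∎

## 6. The ambient groups

We now place $G_0$ inside a group satisfying Proposition 5, with index polynomial in $r$. From here on, $j=336$, and $N$ is the least power of 2 exceeding $jr+j$.

**Proposition 7.** There is a positive integer $Q$ such that, for every $r\ge3$ with $r\equiv1\pmod Q$, there are groups $G_0\le G\trianglelefteq H$ with the following properties.

1. $G_0$ is the group of §5.
2. $H$, $G$ and the element (5) satisfy the hypotheses of Proposition 5, with $L$ and $|H:G|$ independent of $r$.
3. $|G|=O(2^{jr}r^{388})$.

*Proof.* **Step 1: a fixed infinite group.** For $q\in\{7,11,13\}$, let $\Delta_q$ be the hyperbolic triangle group obtained from $\Delta$ by imposing $(sb)^q=1$. Choose torsion-free normal subgroups $\Pi_q\trianglelefteq\Delta_q$ of finite index, contained in the rotation subgroups, as follows.

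- $\Pi_7$ is the fundamental group of the Klein quartic. The genus is 3, and $\Delta_7/\Pi_7\cong\mathrm{PGL}_2(7)$ has order $j$.
- $\Pi_{11}$ is the fundamental group of the compact modular curve of level 11, which has genus 26.
- $\Pi_{13}$ is any such surface subgroup of genus at least $j$. One exists by residual finiteness.

Let $E$ be the image of $\Delta$ in $P_0\times\Delta_7\times\Delta_{11}\times\Delta_{13}$. The orders $8,7,11,13$ of $sb$ in the four factors are pairwise coprime. So, for each $q$, some power of $sb$ equals $sb$ in $\Delta_q$ and is trivial in the other factors.

The normal closure of $sb$ in $\Delta_q$ is the rotation subgroup, because $s=b$ forces $(ab)^2=(ab)^3=1$. Hence $E$ contains
$$\Pi=\Pi_7\times\Pi_{11}\times\Pi_{13}$$
as a normal subgroup of finite index.

The subgroup $\langle s,b\rangle$ of $E$ is finite, so it meets $\Pi$ trivially. The element $\rho=(sb)^{4004}$ is the deck transformation in $P_0$ and is trivial in the other factors. It is therefore a central involution.

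It follows that, for any finite-index $M\le\Pi$ normal in $E$, the groups
$$H=E/M,\qquad G=\Pi/M$$
satisfy the group-theoretic hypotheses of Proposition 5, and $|H:G|=|E:\Pi|$.

**Step 2: maps to a wreath product.** A finite group of isometries of a closed orientable hyperbolic surface acts faithfully on its first cohomology; see [FM, Chapter 6]. So $\mathrm{PGL}_2(7)$ acts faithfully on $\operatorname{Hom}(\Pi_7,\mathbb Z)\cong\mathbb Z^6$. Since its centre is trivial, no element acts as $-1$.

Choose a primitive vector $\phi$ outside the $\pm1$-eigenspaces of all nonidentity elements. Its $j$ translates are pairwise nonproportional.

Surface automorphisms act transitively on primitive vectors [FM, Chapter 6]. We may therefore choose a presentation
$$\Pi_7=\Big\langle A_1,B_1,A_2,B_2,A_3,B_3\ \Big|\ \prod_i[A_i,B_i]=1\Big\rangle$$
in which $\phi(A_1)=1$ and $\phi$ vanishes on the other generators. Define
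$$\psi:\Pi_7\to C_2\wr\mathbb Z=\mathbb F[T,T^{-1}]\rtimes\mathbb Z$$
by sending $A_1$ to the generator of $\mathbb Z$, sending $A_2$ to the polynomial $1$, and killing the other generators. This homomorphism lifts $\phi$ and has nonabelian image.

Precompose $\psi$ with conjugation by coset representatives of $\Pi_7$ in $\Delta_7$. We obtain homomorphisms $\psi_0,\dots,\psi_{j-1}$ lifting pairwise nonproportional $\phi_0,\dots,\phi_{j-1}$.

We isolate one coordinate by the standard commutator argument. Fix $p$, and take $w\in[\Pi_7,\Pi_7]$ with $\psi_p(w)$ nontrivial. All images of $w$ lie in the base group. Replacing $w$ by $hwh^{-1}w^{-1}$ multiplies its image under $\psi_{p'}$ by $1+T^{\phi_{p'}(h)}$. For each $p'\ne p$, make this replacement using an $h$ with $\phi_{p'}(h)=0\ne\phi_p(h)$.

The result is an element $w_p$ killed by every $\psi_{p'}$ with $p'\ne p$, such that
$$\psi_p(w_p)=F_p(T)\ne0,\qquad F_p(1)=0.$$

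Choose $\tau_0\in\Pi_7$ with $\phi_p(\tau_0)\ne0$ for all $p$, and put $\tau=\tau_0^2$. Let $Q$ be a positive integer divisible by all $\phi_p(\tau)$ and by the multiplicative orders of all nonzero roots of the $F_p$ in $\overline{\mathbb F}$. In particular, $Q$ is even.

Finally, choose $g\in\Pi_{11}$ primitive in integral homology, and choose $\kappa_0,\dots,\kappa_j\in\Pi_{13}$ linearly independent in mod 2 homology. None of these choices depends on $r$.

**Step 3: the finite quotients.** Let $r\equiv1\pmod Q$. Reduce the $\psi_p$ modulo $r$ to get a map $\Pi_7\to(C_2\wr C_r)^j$, and let $M_7$ be its kernel. This is the intersection of all $\Delta_7$-conjugates of one kernel, so it is normal in $\Delta_7$.

Let $M_{11}$ and $M_{13}$ be the kernels of
$$\Pi_{11}\to H_1(\Pi_{11};\mathbb Z_N),\qquad \Pi_{13}\to H_1(\Pi_{13};\mathbb F).$$
Put $M=M_7\times M_{11}\times M_{13}$. Then $G=\Pi/M$ satisfies
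$$|G|=O\big((2^rr)^jN^{52}\big)=O(2^{jr}r^{388}).$$

We now work in $G$. Every coordinate of $\tau_0^r$ lies in the base group, so $\tau^r=1$. Each $\phi_p(\tau)$ is coprime to $r$, so $\tau$ projects to a generator of $C_r$ in every coordinate.

Since $r$ is odd and coprime to $Q$, we have $\gcd(F_p,T^r-1)=T-1$. Hence the $r$ elements $\tau^iw_p\tau^{-i}$ span the $(r-1)$-dimensional ideal $(T-1)$ in the $p$th copy of $\mathbb F[T]/(T^r-1)$. Their only nontrivial linear relation is that the product of all $r$ is the identity.

Put
$$x_{ji+p}=\tau^iw_p\tau^{-i}\kappa_p\quad(0\le i<r,\ 0\le p<j),\qquad\sigma=\tau\kappa_j.$$
The $\kappa_p$ are independent central involutions of $G$. As $r$ is odd, the factor $\kappa_p$ removes the one relation in coordinate $p$. So the $x_\nu$ form a basis of an elementary abelian group $A$ of order $2^{jr}$.

The element $\sigma$ has order $2r$ and conjugates $x_\nu$ to $x_{\nu+j}$. If $\sigma^i\in A$, then $r\mid i$. Since $\sigma^r=\kappa_j\notin A$, we get $\langle\sigma\rangle\cap A=1$. The element $g$ has order $N$ and lies in a separate direct factor. Thus $\langle A,\sigma,g\rangle$ is the group $G_0$ of §5.

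The element (5) is the image of the fixed element
$$\prod_{p=0}^{j-1}(g+w_p\kappa_p)+(1+g)^j(\tau\kappa_j)^{-1}\in\mathbb F\Pi.$$
So $L$ can be chosen independently of $r$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Combine Propositions 5, 6 and 7 with (2). There are constants $C\geq 1$ and $c>0$ such that, for all $r\ge3$ with $r\equiv1\pmod Q$,
$$\log VT_4(n_r)\ge c\,2^{jr}/r^{10},\qquad\text{where } n_r=C\,2^{jr}r^{388}.$$
Given a large $n$, choose the largest such $r$ with $n_r\le n$. The ratios $n_{r+Q}/n_r$ are bounded, and $r\le\log n$. Therefore, for some $c'>0$,
$$\log VT_4(n)\ge c'\,n/(\log n)^{398}.$$

For $d>4$, take Cartesian products with the $(d-4)$-dimensional cube. The products are connected, vertex-transitive and $d$-valent. Finite connected graphs factor uniquely into Cartesian primes [S], so nonisomorphic graphs give nonisomorphic products. Hence
$$VT_d(n)\ge VT_4\big(\lfloor n/2^{d-4}\rfloor\big).$$
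This gives the stated lower bound for every fixed $d\ge4$ and all large $n$. The assertion about Cayley graphs follows from (1). ∎

**Proof of Corollary 2.** We use the counting argument of [PSV, §3]. Suppose a connected $d$-valent graph has a vertex-transitive group of order at most $M$. Elements sending one vertex to each of its $d$ neighbours generate a transitive subgroup.

By Lubotzky [L], there are at most $M^{O(d\log M)}$ isomorphism classes of $d$-generated groups of order at most $M$. In each there are at most $M^{\log_2M}$ choices for a vertex stabiliser. There are then at most $n^d$ choices for the neighbourhood of that vertex, and these data determine the graph.

For $M=\exp(\sqrt n/(\log n)^{201})$, the total is $\exp\big(O_d(n/(\log n)^{402})\big)$. By Theorem 1, this is $o(VT_d(n))$. ∎

## References

[CFI] J.-Y. Cai, M. Fürer and N. Immerman, An optimal lower bound on the number of variables for graph identification, *Combinatorica* 12 (1992), 389–410.

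[DGLP] A. Devillers, M. Giudici, C. H. Li and C. E. Praeger, Locally $s$-distance transitive graphs, *J. Graph Theory* 69 (2012), 176–197.

[FM] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[FKPV] F. Fuhlbrück, J. Köbler, I. Ponomarenko and O. Verbitsky, The Weisfeiler–Leman algorithm and recognition of graph properties, arXiv:2005.08887.

[H] T. E. Harris, A lower bound for the critical probability in a certain percolation process, *Proc. Cambridge Philos. Soc.* 56 (1960), 13–20.

[KN] L. G. Kovács and M. F. Newman, Generating transitive permutation groups, *Quart. J. Math. Oxford* 39 (1988), 361–372.

[L] A. Lubotzky, Enumerating boundedly generated finite groups, *J. Algebra* 238 (2001), 194–199.

[MP] B. D. McKay and C. E. Praeger, Vertex-transitive graphs which are not Cayley graphs, I, *J. Austral. Math. Soc. Ser. A* 56 (1994), 53–63.

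[PSV] P. Potočnik, P. Spiga and G. Verret, Asymptotic enumeration of vertex-transitive graphs of fixed valency, *J. Combin. Theory Ser. B* 122 (2017), 221–240. Numbering follows arXiv:1210.5736.

[S] G. Sabidussi, Graph multiplication, *Math. Z.* 72 (1960), 446–457.

[SX] N. Su and B. Xia, Almost all vertex-transitive graphs and digraphs are Cayley, arXiv:2611.23641.

[XZ] B. Xia and S. Zheng, Asymptotic enumeration of minimally transitive permutation groups, arXiv:2608.25792.
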